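\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}[1]{\medbreak\noindent{\it Proof of #1:}\ \ignorespaces}{\hfill$\Box$\medbreak}
\newenvironment{defn}{\medskip\noindent{\bf Definition:}\ \ignorespaces}{\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rd}{\widehat{\R}^d}

\begin{document}

\title{Concentration points and orbits of round balls\\ for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\narrower
\noindent{\bf Abstract:} Let $\Gamma$ be a geometrically finite group of M\"obius transformations of $S^n$, $n\geq 2$, whose limit set is connected, has no local cut points, and lies in no smaller sphere. We prove that a round ball with limit points on both sides of its boundary has a dense orbit among all such balls, unless its boundary contains one of countably many exceptional spheres, each spanned by the limit set of a subgroup. When the limit set is a Sierpi\'nski space, it follows that every geodesic hyperplane is closed or dense in the interior of the convex core, and that every small round neighborhood of a conical limit point can be concentrated at that point. This carries the rigidity theorem of McMullen, Mohammadi and Oh to all dimensions, with no assumption of totally geodesic boundary. We also prove that for every discrete group acting on $S^n$, $n\geq 2$, concentration points are conical, which answers a question of Hong and McCullough.

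}

\bigskip
\noindent{\footnotesize AMS Subject Classification: Primary 30F40; Secondary 20H10, 22E40, 37A17, 57M50}

\section{Introduction}

A discrete group $\Gamma$ of M\"obius transformations of $S^n$ moves open sets as well as points, and much of its behavior near the limit set $\Lambda$ is seen in the way it moves them. One can approach this topologically, by asking which neighborhoods of a limit point can be shrunk onto that point. One can also approach it dynamically, by asking for the closure of the orbit of a round ball, or equivalently of a geodesic hyperplane in $M=\Hy^{n+1}/\Gamma$. We take up both questions for $n\geq 2$.

A limit point $p$ is {\it conical} if there are elements $\gamma_i\in\Gamma$ and points $q\neq r$ such that $\gamma_i(p)\to q$, while $\gamma_i\to r$ locally uniformly on $S^n-\{p\}$. It is a {\it controlled concentration point} if this can be arranged with $q=p$; see \cite{AHM} for equivalent formulations. The next notions are taken from \cite{AHM,HM}.

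\begin{defn}
An open set $U$ {\it can be concentrated} at $p$ if each neighborhood of $p$ contains a translate of $U$ that contains $p$. If this holds for all sufficiently small connected open neighborhoods $U$ of the limit point $p$, then $p$ is a {\it concentration point}.
\end{defn}

Hong and McCullough \cite{HM} worked out the case $n=1$. They proved that concentration points of Fuchsian groups are conical, and left open whether the same is true in higher dimensions. Their main theorem is a partial converse: at a conical limit point of a finitely generated Fuchsian group, every small interval or its complement can be concentrated. They also showed that the option of passing to the complement is needed. On the circle every small connected neighborhood is round. In higher dimensions this is not so, and a second notion appears.

\begin{defn}
The limit point $p$ is a {\it round concentration point} if every sufficiently small open round ball containing $p$ can be concentrated at $p$.
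\end{defn}

To find such points one must understand orbits of balls. Let $\B$ be the space of open round balls in $S^n$. For $D\in\B$ put $D^\vee=S^n-\overline D$, and let $P_D\subset\Hy^{n+1}$ be the hyperplane bounded by $\partial D$. The open set
$$\B^*=\{D\in\B : D \text{ and } D^\vee \text{ both meet }\Lambda\}$$
corresponds to the hyperplanes that meet the interior $M^*$ of the convex core of $M$.

When $\Gamma$ is a lattice, every orbit in $\B^*$ is closed or dense, by theorems of Ratner \cite{R} and Shah \cite{Sh}. In infinite volume and for $n=2$, McMullen, Mohammadi and Oh proved the same for convex cocompact acylindrical manifolds, first with totally geodesic boundary \cite{MMO1} and then in general \cite{MMO2}. Benoist and Oh \cite{BO} extended this to geometrically finite manifolds. For $n\geq 3$, Lee and Oh \cite{LO} classified the closures of geodesic planes of all dimensions when the convex core is compact and has totally geodesic boundary. We know of no earlier result of this kind for $n\geq 3$ that allows the boundary to be bent, or allows a limit set such as the Menger curve. For a survey see \cite{O}.

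Some hypothesis on $\Lambda$ is necessary. Quasifuchsian manifolds can contain planes with wild closures \cite{MMO1}, and for the Apollonian gasket an infinite union of closed planes need not be dense \cite{Z}. In both cases the limit set has a {\it local cut point}, that is, a point that disconnects some connected open subset of $\Lambda$. This is the only topological feature of a connected limit set that we need to exclude.

\begin{defn}
The group $\Gamma$ is {\it acylindrical} if it is finitely generated and geometrically finite, and $\Lambda$ is connected, has no local cut points, and is not contained in a round $(n-1)$-sphere.
\end{defn}

\noindent The last requirement is Zariski density. For a torsionfree convex cocompact group, the other requirements depend only on the abstract group: they say that $\Gamma$ does not split over a trivial or cyclic subgroup \cite{B2}.

\begin{defn}
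A round sphere $\sigma$ with $1\leq\dim\sigma\leq n-1$ is {\it exceptional} if the limit set of its stabilizer $\Gamma_\sigma$ disconnects $\Lambda$ and lies in no smaller round sphere.
\end{defn}

\noindent An exceptional sphere is spanned by finitely many fixed points of loxodromic elements, so there are only countably many of them.

Our results are as follows. In the first three items $\Gamma$ is an acylindrical group acting on $S^n$, $n\geq 2$.

\begin{enumerate}
\item[{\rm1.}] Let $X$ be a proper closed invariant subset of $\B^*$. Then there are finitely many exceptional spheres such that the boundary of each ball in $X$ contains a translate of one of them (theorem~\ref{main}). In particular, a ball in $\B^*$ whose boundary contains no exceptional sphere has a dense orbit.

\item[{\rm2.}] If all exceptional spheres have dimension $n-1$, then every hyperplane meeting $M^*$ is closed or dense in $M^*$, and any infinite family of closed ones has dense union (corollary~\ref{dichotomy}). This applies whenever $\Lambda$ is a Sierpi\'nski space (proposition~\ref{sier}). Exceptional spheres of lower dimension do occur, and they can carry uncountably many orbits that are not dense (proposition~\ref{bend}).

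\item[{\rm3.}] Under the hypothesis of item~2, every conical limit point is a round concentration point (theorem~\ref{round}). Unlike the Fuchsian case, no passage to complements is needed.

\item[{\rm4.}] For an arbitrary discrete group acting on $S^n$, $n\geq 2$, every concentration point is conical. If $\Lambda$ has topological dimension at most $n-2$, every concentration point is a controlled concentration point (theorem~\ref{conical}).
\end{enumerate}

\noindent When $\partial D$ contains an exceptional sphere of dimension less than $n-1$, we do not determine the closure of the orbit of $D$ completely.

The proof of item~1 uses minimal sets and polynomial divergence, a method due to Margulis \cite{Ma} and applied to hyperplanes in \cite{Sh}. In infinite volume it needs a compact set to which unipotent orbits return at all scales. That idea and the form of our set $W$ come from \cite{MMO1,MMO2}, where the returns are obtained from moduli of annuli in the plane. We obtain them from the connectivity of the Cayley graph. It was observed in \cite{MMO2} that a compact set carrying the fundamental group meets every plane in $M^*$, and we localize this observation at each point where $\Lambda$ crosses $\partial D$. The crossing points may lie in a sphere of lower dimension than $\partial D$. We therefore use only the unipotent subgroup that belongs to the sphere they span, and this is how the exceptional spheres arise.

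We assume the basic theory of M\"obius groups and of geometrical finiteness, for which see \cite{B1,K}. In particular we use the convergence property: a sequence of distinct elements of $\Gamma$ has a subsequence that converges to a constant, locally uniformly on the complement of one point. Section~2 is independent of the rest of the paper. Sections~3 and~4 prepare for the proof of theorem~\ref{main} in \S5, and \S\S6 and~7 contain the application to concentration and the example.

\section{Concentration points in higher dimensions}

The argument of \cite{HM} for Fuchsian groups uses the endpoints of a closed geodesic as the boundary of a neighborhood. In higher dimensions we construct a suitable neighborhood directly. The construction depends on the fact that a closed set of dimension at most $n-2$ cannot disconnect an open $n$-ball \cite[Chapter~IV]{HW}. Distances in this section are spherical.

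\begin{theorem}\label{conical}
Let $\Gamma$ be a discrete group of M\"obius transformations of $S^n$, $n\geq 2$, and let $p$ be a concentration point. Then $p$ is a conical limit point. If $\Lambda$ has topological dimension at most $n-2$, then $p$ is a controlled concentration point.
\end{theorem}

\begin{pf}{\ref{conical}}
We prove the two assertions together. Suppose either (A) that $p$ is not conical, or (B) that $\dim\Lambda\leq n-2$ and $p$ is not a controlled concentration point. Choose a set $Q$ of two points outside the orbit $\Gamma p$, and in case~(B) outside $\Lambda$. For $\gamma\in\Gamma$ let $d_\gamma>0$ be the distance from $\gamma p$ to $\gamma Q$. Put
$$\Gamma_k=\{\gamma\in\Gamma: d_\gamma>2^{-k}\},\qquad E_k=\overline{\Gamma_k\,p}.$$

Consider a sequence of distinct elements $\gamma_i\in\Gamma_k$. After passing to a subsequence, $\gamma_ip\to q$, and $\gamma_i\to r$ away from one point $s$. Some point of $Q$ differs from $s$, so $q\neq r$, and therefore $s=p$. In case~(A) this is impossible, so $\Gamma_k$ is finite. In case~(B) it is impossible with $q=p$. In both cases we conclude that
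\begin{enumerate}
\item[(i)] $E_k$ is a closed set of dimension at most $n-2$, disjoint from $\Gamma Q$, and
\item[(ii)] some neighborhood of $p$ contains $\gamma p$ for only finitely many $\gamma\in\Gamma_k$.
\end{enumerate}

Fix a large $m$. Let $U_m$ be an open ball about $p$, of radius at most $2^{-m}$, that satisfies~(ii) for $k=m$. Given $U_k$, form $U_{k+1}$ by adjoining the set
$$B(\gamma p,2^{1-k})-(E_{k+1}-U_k)$$
for every $\gamma\in\Gamma_{k+1}-\Gamma_k$ with $\gamma p\in U_k$. By~(i) this set is open and connected. It contains $\gamma p$, and since $d_\gamma\leq 2^{-k}$ it contains a point of $\gamma Q$. Hence $U=\bigcup_{k\geq m}U_k$ is a connected open neighborhood of $p$, and it lies within distance $5\cdot 2^{-m}$ of $p$.

The sets $E_k$ increase with $k$, so a point of $E_{k+1}$ that is not in $U_k$ is never adjoined later. That is, $U\cap E_{k+1}=U_k\cap E_{k+1}$ for $k\geq m$. Now suppose $\gamma p\in U$. If $\gamma\in\Gamma_m$, then $\gamma p\in U_m$, which happens for only finitely many $\gamma$. Otherwise $\gamma\in\Gamma_{k+1}-\Gamma_k$ for some $k\geq m$. Then $\gamma p\in U_k$, and so $U$ meets $\gamma Q$.

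Thus only finitely many translates $\gamma^{-1}U$ contain $p$ and miss $Q$, and $U$ cannot be concentrated at $p$. Since $m$ was arbitrary, $p$ is not a concentration point.
\end{pf}

Theorem~4.2 of \cite{HM} gives a Fuchsian Schottky group with uncountably many concentration points that are not controlled. By theorem~\ref{conical}, all of them cease to be concentration points when the same group acts on $S^2$.

\section{Crossing sets}

In this section we attach to each ball in $\B^*$ the set of points at which $\Lambda$ crosses its boundary. We show that the hyperplane returns to a fixed compact part of $M^*$ near every such point.

Throughout \S\S3--5, $\Gamma$ is acylindrical. The conclusions of theorem~\ref{main} pass from a subgroup of finite index to $\Gamma$, so by Selberg's lemma we may assume for its proof that $\Gamma$ is torsionfree and preserves orientation. A connected limit set of a geometrically finite group is locally connected \cite{B3}. When applied to subsets of $\B^*$, the word ``closed'' means closed in $\B^*$.

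Write $S^n=\R^n\cup\{\infty\}$ and $\Hy^{n+1}=\R^n\times(0,\infty)$, and let $G$ be the full M\"obius group. After a conjugation, $o=(0,1)$ is an interior point of the convex hull of $\Lambda$. We put
$$u_t(x)=x+t,\qquad a_r(x)=rx,\qquad D_0=\{x\in\R^n:x_n>0\},$$
so that $u_ta_r(o)=(t,r)$.

\begin{defn}
The {\it crossing set} of $D\in\B^*$ is
$$F(D)=\overline{\Lambda\cap D}\ \cap\ \overline{\Lambda\cap D^\vee}\subseteq\partial D.$$
The smallest round sphere containing $F(D)$ is denoted by $\sigma(D)$.
\end{defn}

\begin{lemma}\label{cross}
Let $D\in\B^*$.
\begin{enumerate}
\item[{\rm(a)}] A connected subset of $\Lambda$ that meets both $D$ and $D^\vee$ meets $F(D)$.
\item[{\rm(b)}] $F(D)$ is nonempty and has no isolated points. Hence $1\leq\dim\sigma(D)\leq n-1$.
\item[{\rm(c)}] If $D_i\to D$, then every point of $F(D)$ is a limit of points $\xi_i\in F(D_i)$.
\end{enumerate}
\end{lemma}

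\begin{pf}{\ref{cross}}
Suppose that $\partial D$ contains a nonempty open subset of $\Lambda$. Choose a loxodromic element whose attracting fixed point lies in that subset. Its powers move any finite set of limit points, other than the repelling fixed point, into $\partial D$. Every such finite set then lies in a round $(n-1)$-sphere, and so does $\Lambda$, contrary to hypothesis. Hence $\Lambda$ is the union of the closed sets $\overline{\Lambda\cap D}$ and $\overline{\Lambda\cap D^\vee}$, and (a) follows.

Since $\Lambda$ is connected, $F(D)$ is nonempty. Let $\xi\in F(D)$, and let $N$ be a small connected open neighborhood of $\xi$ in $\Lambda$. Then $N-\{\xi\}$ is connected and meets both $D$ and $D^\vee$, so it meets $F(D)$. This proves~(b). For large $i$ the set $N$ also meets both $D_i$ and $D_i^\vee$, so it meets $F(D_i)$. This proves~(c).
\end{pf}

\begin{lemma}\label{return}
There is a compact set $\K\subset\B^*$ with the following property. For every $D\in\B^*$ and every $\xi\in F(D)$, there are $\gamma_i\in\Gamma$ with $\gamma_io\to\xi$ and $\gamma_i^{-1}D\in\K$. Conversely, if $\gamma_io\to\xi$ and $\gamma_i^{-1}D$ converges in $\B^*$, then $\xi\in F(D)$.
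\end{lemma}

\begin{pf}{\ref{return}}
By geometrical finiteness \cite{B1}, there is an invariant family of disjoint horoballs at the parabolic fixed points, missing $o$ and falling into finitely many orbits, such that $\Gamma$ acts cocompactly on the part of the convex hull outside them. The stabilizer of a horoball is finitely generated, and acts cocompactly on the intersection of its boundary with the convex hull.

It follows that there is a constant $R$ such that any two points of $\Gamma o$ are joined by a chain of points of $\Gamma o$ with two properties. Its steps have length at most $3R$, and it stays within $R$ of the union of the geodesic segment between the two points and the horoballs which that segment meets. To form the chain, follow the segment while it is outside the horoballs, and go around each horoball by a word in the generators of its stabilizer.

Let $K$ be the union of the segments $[o,\gamma o]$ of length at most $3R$, and let $\K$ be the set of balls $D$ for which $P_D$ meets $K$. This set is compact. It lies in $\B^*$ because $K$ lies in the interior of the convex hull.

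Suppose that $\xi\in F(D)$ is not a parabolic fixed point. Choose two sequences of orbit points converging to $\xi$, one on each side of $P_D$. The segments joining them converge to $\xi$. So do the horoballs that these segments meet, because no horoball has $\xi$ in its closure and, in the ball model, only finitely many have diameter above a given bound. The corresponding chains therefore converge to $\xi$. Each chain has a step that meets $P_D$. If this step starts at $\gamma_io$, then $P_D$ meets $\gamma_iK$, so $\gamma_i^{-1}D\in\K$ and $\gamma_io\to\xi$.

There are only countably many parabolic fixed points, so by lemma~\ref{cross}(b) the points just treated are dense in $F(D)$. A diagonal argument gives the first assertion for all $\xi\in F(D)$.

For the converse, let $\gamma_i^{-1}D\to D'\in\B^*$. We may assume that $\gamma_i\to\xi$ away from one point $s$. Choose limit points $\eta\in D'$ and $\eta'\in D'^\vee$, both different from $s$. For large $i$ we have $\gamma_i\eta\in D$ and $\gamma_i\eta'\in D^\vee$, and both sequences converge to $\xi$.
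\end{pf}

In particular, every orbit in $\B^*$ meets $\K$. By Zorn's lemma, every nonempty closed invariant subset of $\B^*$ therefore contains a {\it minimal set}, that is, a minimal nonempty closed invariant subset.

\begin{lemma}\label{minimal}
On a minimal set $X_0\subseteq\B^*$, the sphere $\sigma(D)$ has constant dimension and depends continuously on $D$.
\end{lemma}

\begin{pf}{\ref{minimal}}
Let $D_i\to D$, and choose $\dim\sigma(D)+2$ points of $F(D)$ that span $\sigma(D)$. By lemma~\ref{cross}(c) they are limits of points of $F(D_i)$. So for large $i$, the sphere $\sigma(D_i)$ contains a sphere of dimension $\dim\sigma(D)$, and these spheres converge to $\sigma(D)$. The subset of $X_0$ on which $\dim\sigma$ is least is thus closed and invariant, so it is all of $X_0$. Continuity follows.
\end{pf}

We will recognize dense sets of balls by the next lemma, whose case $n=2$ is in \cite{MMO1}. Let $G^\circ$ be the identity component of $G$, and let $\mathcal R$ be the set of $\Gamma g\in\Gamma\backslash G^\circ$ for which $g(0)$ and $g(\infty)$ lie in $\Lambda$. The Bowen--Margulis--Sullivan measure has support $\mathcal R$, and it is finite because $\Gamma$ is geometrically finite \cite{Su1}. Since $\Gamma$ is Zariski dense, the right action of the $a_r$ is mixing for this measure \cite{W}. We need only one consequence: there is a point $\Gamma g\in\mathcal R$ such that every point of $\mathcal R$ is a limit of points $\Gamma ga_{r_i}$ with $r_i\to\infty$.

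\begin{lemma}\label{sweep}
Let $X\subseteq\B^*$ be closed and invariant. If the boundaries of the balls in $X$ cover a nonempty open subset of $\Lambda$, then $X=\B^*$.
\end{lemma}

\begin{pf}{\ref{sweep}}
Every orbit in $\Lambda$ is dense, so these boundaries cover all of $\Lambda$. With $g$ as above, choose $D\in X$ with $g(\infty)\in\partial D$. Write $D=gu_tmD_0$, where $t\in\R^n$ and $m\in SO(n)$. The boundary of any $D'\in\B^*$ contains two limit points, so $D'=g'mD_0$ for some $\Gamma g'\in\mathcal R$. Choose $\gamma_i\in\Gamma$ and $r_i\to\infty$ with $\gamma_iga_{r_i}\to g'$. Then
$$\gamma_iD=(\gamma_iga_{r_i})\,u_{t/r_i}\,mD_0\longrightarrow g'mD_0=D',$$
so $D'\in X$.
\end{pf}

\section{Recurrence at all scales}

We now turn the returns given by lemma~\ref{return} into returns of a group of translations. Fix a minimal set $X_0\subseteq\B^*$, and let $d$ be the dimension of $\sigma(D)$ for $D\in X_0$. Let $\R^d\subset\R^n$ be spanned by the first $d$ coordinates, and put $\Rd=\R^d\cup\{\infty\}\subseteq\partial D_0$. In $Z=\Gamma\backslash G$ consider the subsets
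$$Z^*=\{\Gamma g: gD_0\in\B^*\},\qquad
Z_0=\{\Gamma g: gD_0\in X_0 \text{ and } \sigma(gD_0)=g\Rd\}.$$
The first is open in $Z$. The second is nonempty, and it is closed in $Z^*$ by lemma~\ref{minimal}. Both are invariant under right multiplication by $a_r$, and by $u_t$ for $t\in\R^d$.

The return times will form sets of the following kind, a version of the hyperplane diffuse sets of \cite{BFKRW}.

\begin{defn}
A closed set $T\subseteq\R^d$ is {\it $\delta$-diffuse} if for every $t\in T$, every $r>0$, and every affine hyperplane of $\R^d$, some point of $T$ within distance $r$ of $t$ is at distance at least $\delta r$ from the hyperplane.
\end{defn}

\noindent This property is preserved by translations and dilations, and a nonempty $\delta$-diffuse set is unbounded. Any sequence of closed sets containing $0$ has a subsequence that converges in the Chabauty topology. If the sets are $\delta$-diffuse, so is the limit.

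\begin{lemma}\label{poly}
There is a constant $\kappa=\kappa(\delta,d)>0$ such that
$$\max_{t\in T,\ |t|\leq R}|f(t)|\ \geq\ \kappa\max_{|t|\leq R}|f(t)|$$
for every $\delta$-diffuse set $T$ containing $0$, every $R>0$, and every polynomial $f$ on $\R^d$ of degree at most $2$. In particular, $T$ lies in no proper round subsphere of $\Rd$.
\end{lemma}

\begin{pf}{\ref{poly}}
By rescaling we may take $R=1$. If there were no such $\kappa$, we could pass to a limit and obtain a $\delta$-diffuse set $T$ containing $0$ and a nonzero polynomial vanishing on $T'=T\cap\{|t|<1\}$. Choose a nonzero polynomial of least degree that vanishes on $T'$. It is not constant, and by the choice of degree its gradient is nonzero at some $t\in T'$. Near $t$, the set $T$ then lies in a smooth hypersurface. The points of $T$ within $r$ of $t$ are at distance $o(r)$ from its tangent hyperplane, a contradiction.
\end{pf}

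\begin{proposition}\label{recur}
There are $\delta>0$ and nonempty compact sets $W\subseteq W_1\subseteq Z_0$ with the following property. For every $y\in W$ there is a $\delta$-diffuse set $T\subseteq\R^d$, containing $0$, such that
$$yu_t\in W\quad\text{and}\quad yu_ta_r\in W_1\qquad\text{for all } t\in T \text{ and } r>0.$$
\end{proposition}

\begin{pf}{\ref{recur}}
By lemma~\ref{minimal} there is an $R$ such that the convex hull of $\sigma(D)$ passes within $R$ of $o$ for every $D\in X_0\cap\K$. The set of points $\Gamma g\in Z_0$ having a representative with $gD_0\in\K$ and $\operatorname{dist}(go,o)\leq R$ is compact. Let $O$ be an open neighborhood of it in $Z_0$ whose closure $\overline O$ in $Z_0$ is compact.

For $z=\Gamma g\in Z_0$, put $F_z=\R^d\cap g^{-1}F(gD_0)$. If $\tau\in F_z$, lemma~\ref{return} gives $\gamma_io\to g(\tau)$ with $\gamma_i^{-1}gD_0\in\K$. Each $\gamma_io$ is within $R$ of a point of the convex hull of $g\Rd$, and this point has the form $gu_{t}a_{r}(o)$ with $t\in\R^d$. Therefore
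\begin{equation}\label{eq:near}
zu_ta_r\in O\ \text{ for pairs $(t,r)\in\R^d\times(0,\infty)$ arbitrarily close to } (\tau,0).
\end{equation}

The set $F_z$ lies in no affine hyperplane of $\R^d$, since $F(gD_0)$ spans $g\Rd$. By lemma~\ref{cross}(c) and the compactness of $\overline O$, there are constants $L\geq 1$ and $0<\eta<1$ such that for every $z\in\overline O$, the set $F_z$ contains points $t_0,\ldots,t_d$ satisfying
\begin{equation}\label{eq:spread}
|t_k|<L \text{ for all $k$, and each affine hyperplane is more than $2\eta$ from some $t_k$.}
\end{equation}
This condition is open. By \eqref{eq:near} we may perturb the $t_k$, keeping \eqref{eq:spread}, and choose $r_k\leq\eta/(2L)$, so that $zu_{t_k}a_{r_k}\in O$ for $0\leq k\leq d$. The same $(t_k,r_k)$ then serve for all points of $Z_0$ near $z$. So finitely many choices serve for all of $\overline O$, and we may assume that always $r_k\geq c$ for a constant $c>0$.

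Now fix $z\in O$. For each finite word $w$ in the letters $0,\ldots,d$ we define a pair $(t_w,r_w)$ with $z_w=zu_{t_w}a_{r_w}\in O$. The empty word is given the pair $(0,1)$. If $(t_k,r_k)$ are the pairs chosen for $z_w$, put
$$t_{wk}=t_w+r_wt_k,\qquad r_{wk}=r_wr_k,$$
so that $z_{wk}=z_wu_{t_k}a_{r_k}$. Along each infinite word the points $t_w$ converge. Let $T'$ be the compact set of these limits, and $T'_w$ the part of it that comes from words beginning with $w$.

Since $r_k\leq 1/2$, the set $T'_w$ lies within $2Lr_w$ of $t_w$. In particular $T'_{wk}$ lies within $\eta r_w$ of $t_{wk}$. So by \eqref{eq:spread}, each affine hyperplane is at distance at least $\eta r_w$ from some point of $T'_w$.

Let $t\in T'$ and $0<r\leq 1$. Take the shortest initial segment $w$ of a word for $t$ with $4Lr_w\leq r$. It is not the empty word, so $4Lr_w\geq cr$. All of $T'_w$ lies within $r$ of $t$. Hence $T'$ satisfies the condition for $\delta$-diffuseness at all scales $r\leq 1$, with $\delta=\eta c/(4L)$. Moreover $zu_ta_r=z_wu_sa_\rho$, where $s=(t-t_w)/r_w$ and $\rho=r/r_w$. This point lies in the compact set
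$$W_1=\overline O\cdot\{u_sa_\rho: s\in\R^d,\ |s|\leq 2L,\ 4L\leq\rho\leq 4L/c\}\subseteq Z_0.$$

Define $W$ to be the set of $y\in Z$ for which there is a $\delta$-diffuse set $T$ containing $0$ with $yu_ta_r\in W_1$ for all $t\in T$ and $r>0$. It lies in $W_1$, and it is closed, as one sees by taking limits of the sets $T$. If $T$ serves for $y$ and $t\in T$, then $T-t$ serves for $yu_t$.

It remains to see that $W$ is nonempty. Fix $t\in T'$, and put $y_i=zu_ta_{1/i}$ and $T_i=i(T'-t)$. Then $y_iu_sa_r\in W_1$ for $s\in T_i$ and $r\leq i$, and $T_i$ is $\delta$-diffuse at all scales up to $i$. A subsequence of the pairs $(y_i,T_i)$ converges, and its limit gives a point of $W$.
\end{pf}

\section{Orbits of round balls}

This section contains the proof of the main theorem. We keep the notation of \S4, and use the following form of the Lorentz model. Let $V$ be the space of functions
$$f(x)=\alpha|x|^2+b\cdot x+\beta$$
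on $\R^n$, with the quadratic form $|b|^2-4\alpha\beta$. The group $G$ acts linearly on $V$, preserving this form, by the rule $(gf)(gx)=|g'(x)|\,f(x)$. We identify a unit vector $f$ with the ball on which it is positive, so that $D_0$ is the coordinate function $x_n$. Null lines correspond to points of $S^n$, and the line of constant functions corresponds to $\infty$.

Let $E\subset V$ be the span of $1,x_{d+1},\ldots,x_n$. It consists of the functions that are invariant under translation by $\R^d$. The pointwise stabilizer of $E$ in $G$ is the group
$$U=\{u_tk: t\in\R^d,\ k\in O(d)\},$$
where $O(d)$ acts on the first $d$ coordinates. Note that $Z_0U=Z_0$.

\begin{lemma}\label{drift}
Let $(f_i^1,\ldots,f_i^\nu)$ be a sequence in $V^\nu-E^\nu$ converging to $(f^1,\ldots,f^\nu)\in E^\nu$. Let $T$ be a $\delta$-diffuse set containing $0$, and let $\epsilon>0$. After passing to a subsequence, there are $t_i\in T$ and constants $c^1,\ldots,c^\nu$ such that
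$$u_{-t_i}f_i^k\to f^k+c^k\ \text{ for each $k$},\qquad \kappa\epsilon\leq\max_k|c^k|\leq\epsilon.$$
\end{lemma}

\begin{pf}{\ref{drift}}
For $f$ as above and $t\in\R^d$ we have
$$(u_{-t}f)(x)=f(x+t)=f(x)+2\alpha\,t\cdot x+\bigl(f(t)-f(0)\bigr).$$
Put $p_i^k(t)=f_i^k(t)-f_i^k(0)$, a polynomial on $\R^d$. For each $i$ these polynomials are not all zero, and their coefficients tend to $0$ as $i\to\infty$. So there are $R_i\to\infty$ with $\max_k\max_{|t|\leq R_i}|p_i^k(t)|=\epsilon$. Averaging the values at $t$ and $-t$ shows that the coefficient $\alpha_i^k$ of $|t|^2$ satisfies $|\alpha_i^k|R_i^2\leq\epsilon$. By lemma~\ref{poly} there are $t_i\in T$ with $|t_i|\leq R_i$ and $\max_k|p_i^k(t_i)|\geq\kappa\epsilon$. Then $\alpha_i^kt_i\to 0$, and along a subsequence each $p_i^k(t_i)$ has a limit $c^k$.
\end{pf}

\begin{proposition}\label{isolate}
Let $X$ be a proper closed invariant subset of $\B^*$, and let $X_0\subseteq X$ be a minimal set. Then there are a ball $D\in X_0$ and an open neighborhood $\N$ of $D$ such that $\sigma(D)\subseteq\sigma(D')$ for every $D'\in X\cap\N$.
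\end{proposition}

\begin{pf}{\ref{isolate}}
Take $W$ and $W_1$ from proposition~\ref{recur}. Since $W$ is compact, there is a set $Y$ that is minimal among the closed $U$-invariant subsets of $Z$ meeting $W$. For every $y\in Y\cap W$, the orbit $yU$ is dense in $Y$. In particular $Y\subseteq\overline{Z_0}$.

Let $A$ be the group of maps $\ell(x)=\rho x+v$ with $\rho>0$ and $v\perp\R^d$. It normalizes $U$, and it acts on $E$ by
$$\ell\cdot 1=\rho,\qquad \ell\cdot x_k=x_k-v_k\quad(k>d).$$
The set $S=\{\ell\in A: Y\ell\subseteq Y\}$ is a closed semigroup. An element $\ell\in A$ belongs to $S$ as soon as $y\ell\in Y$ for one $y\in Y\cap W$, because then $Y\ell=\overline{y\ell U}$.

\medskip
\noindent{\it Step 1: $S$ contains a nontrivial one-parameter semigroup $\{\ell_\tau\}_{\tau\geq 0}$.}

Let $y=\Gamma g\in Y\cap W$. Choose $t_i\to\infty$ in $\R^d$ so that the points $yu_{t_i}$ lie in $W$ and converge, say to $y'\in Y\cap W$. Write $yu_{t_i}=y'g_i$ with $g_i\to 1$ in $G$.

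We claim that infinitely many of the $g_i$ move $\infty$. If not, then for large $i$ and $j$ the map
$$\phi=u_{t_i}g_i^{-1}g_ju_{-t_j}\in g^{-1}\Gamma g$$
is a Euclidean similarity, with ratio $\lambda$ as close to $1$ as we wish. It is not the identity when $j$ is much larger than $i$. As $r\to\infty$, the hyperbolic distance that $\phi$ moves the point $a_r(o)$ tends to $|\log\lambda|$. But $ya_r$ stays in the compact set $W_1$, over which the injectivity radius of $M$ has a positive lower bound. This contradiction proves the claim.

Passing to a subsequence, we have $g_i\cdot 1\notin E$ for all $i$. Apply lemma~\ref{drift} to the tuples $g_i\cdot(1,x_{d+1},\ldots,x_n)$, with a small $\epsilon$ and with the diffuse set belonging to $y'$. We obtain $s_i\in\R^d$ with $y'u_{s_i}\in Y\cap W$ and
$$u_{-s_i}g_i\cdot(1,x_{d+1},\ldots,x_n)\longrightarrow\ell\cdot(1,x_{d+1},\ldots,x_n),$$
where $\ell\in A$ is not the identity and is within $O(\epsilon)$ of it.

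Orbits of real algebraic groups are locally closed, so $G/U$ is homeomorphic to the orbit of this tuple. Hence there are $h_i\in U$ with $u_{-s_i}g_ih_i\to\ell$. We may assume that $y'u_{s_i}\to y''\in Y\cap W$. The points
$$y'g_ih_i=(y'u_{s_i})(u_{-s_i}g_ih_i)$$
lie in $Y$, so $y''\ell\in Y$, and $\ell\in S$.

Letting $\epsilon\to 0$, we find elements $\exp\theta_i\in S$ with $\theta_i\neq 0$ and $\theta_i\to 0$. Let $\theta$ be a limit of the $\theta_i/|\theta_i|$. Then $\ell_\tau=\exp\tau\theta$ is a limit of powers of these elements, so it lies in $S$ for every $\tau\geq 0$.

\medskip
For the rest of the proof, fix $y=\Gamma g\in Y\cap W$ and put $D=gD_0$. Thus $D\in X_0$ and $\sigma(D)=g\Rd$. In steps~2 and~3 we suppose for contradiction that there are balls $D_i\in X$ converging to $D$ with $\sigma(D)\not\subseteq\partial D_i$.

Let $\overline X$ be the closure of $X$ in $\B$. Let $\Sigma$ be the set of unit vectors $f\in E$ such that $g'f\in\overline X$ for all $\Gamma g'\in Y$. Since $U$ fixes $f$, it is enough to check this for a single $\Gamma g'\in Y\cap W$. We have $x_n\in\Sigma$, and $\ell\Sigma\subseteq\Sigma$ for $\ell\in S$.

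\medskip
\noindent{\it Step 2: $\Sigma$ contains vectors $f$ with $f(0)\neq 0$ arbitrarily close to $x_n$.}

Let $f_i$ be the unit vector of $g^{-1}D_i$. Then $f_i\to x_n$, and $f_i$ does not vanish identically on $\R^d$. If $f_i\in E$ for infinitely many $i$, these vectors are as required. Otherwise apply lemma~\ref{drift} with the diffuse set belonging to $y$. We obtain $t_i$ with $u_{-t_i}f_i\to x_n+c$, where $\kappa\epsilon\leq|c|\leq\epsilon$, and we may assume that $yu_{t_i}\to\Gamma g'\in Y\cap W$. Since $(gu_{t_i})(u_{-t_i}f_i)=D_i\in X$, we get $g'(x_n+c)\in\overline X$. Therefore $x_n+c\in\Sigma$.

\medskip
\noindent{\it Step 3: The contradiction.}

We first find $f\in\Sigma$ with $gf\in\B^*$ that is moved by some $\ell_\tau$. If some $\ell_\tau$ moves $x_n$, take $f=x_n$. Otherwise $g\ell_\tau D_0=D$ for all $\tau$. Then $y\ell_\tau$ lies in $Y\cap Z^*\subseteq Z_0$, and so
$$g\ell_\tau\Rd=\sigma(D)=g\Rd.$$
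This forces every $\ell_\tau$ to be a dilation $a_\rho$. For $f\in E$ we have $a_\rho f=f+(\rho-1)f(0)$, so step~2 supplies the required $f$.

In either case $\ell_\tau f=f+c(\tau)$ for a continuous nonconstant function $c$ with $c(0)=0$. As $\B^*$ is open, there is an open interval $I$ such that $g(f+c)\in\overline X\cap\B^*=X$ for all $c\in I$. The boundaries of these balls cover the open set $g\{x\in\R^n:-f(x)\in I\}$. This set contains limit points, because each of the boundaries contains infinitely many by lemma~\ref{cross}(b). By lemma~\ref{sweep}, $X=\B^*$, contrary to hypothesis.

\medskip
\noindent{\it Step 4: Conclusion.}

We now know that every $D'\in X$ sufficiently close to $D$ has $g\Rd\subseteq\partial D'$. Such a ball has the form $D'=gmD_0$, where $m$ is a rotation close to the identity that fixes $\R^d$ pointwise. Choose $\N$ so small that this holds throughout $X\cap\N$, with $W_1m\subseteq Z^*$.

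Let $T$ be the diffuse set belonging to $y$, and let $t\in T$. The rotation $m$ commutes with $u_t$ and $a_r$, so $\Gamma gmu_ta_r$ lies in the compact set $W_1m$ for all $r>0$. Hence for some $r_i\to 0$ we can write $gmu_ta_{r_i}=\gamma_ig_i'$, where $\gamma_i\in\Gamma$ and $g_i'\to g'$ with $g'D_0\in\B^*$. Then $\gamma_io\to g(t)$, and $\gamma_i^{-1}D'=g_i'D_0\to g'D_0$. By the converse part of lemma~\ref{return}, $g(t)\in F(D')$. So $\sigma(D')$ contains $gT$, which spans $\sigma(D)$ by lemma~\ref{poly}.
\end{pf}

\begin{theorem}\label{main}
Let $\Gamma$ be an acylindrical group acting on $S^n$, $n\geq 2$, and let $X$ be a proper closed invariant subset of $\B^*$. Then there are finitely many exceptional spheres $\sigma_1,\ldots,\sigma_k$ such that the boundary of each ball in $X$ contains a translate of some $\sigma_j$. If $\sigma_j$ has dimension $n-1$, the two balls it bounds have closed discrete orbits in $\B^*$.
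\end{theorem}

\begin{pf}{\ref{main}}
Let $X_0\subseteq X$ be a minimal set, and take $D$ and $\N$ from proposition~\ref{isolate}. By lemma~\ref{minimal}, the map $\sigma$ is constant on $X_0\cap\N$. The translates of $\N$ cover $X_0$, by minimality. So $\sigma$ is locally constant on $X_0$, and it takes only finitely many values on the compact set $X_0\cap\K$.

It follows that the elements $\gamma$ with $\gamma^{-1}D\in\K$ lie in finitely many right cosets of the stabilizer $\Gamma_{\sigma(D)}$. By lemma~\ref{return}, the limit set of this stabilizer contains $F(D)$. This limit set lies in $\sigma(D)\subseteq\partial D$, so it spans $\sigma(D)$, and by lemma~\ref{cross}(a) it disconnects $\Lambda$. Thus $\sigma(D)$ is exceptional.

If $\sigma(D)=\partial D$, then the local constancy of $\sigma$ shows that $X_0$ is discrete. In this case $X_0=\Gamma D$, so the orbits of $D$ and $D^\vee$ are closed and discrete.

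Now let $X_0$ range over all minimal subsets of $X$. The closure of each orbit in $X$ contains a minimal set, so each orbit meets one of the open sets $\N$. Finitely many translates of these open sets cover the compact set $X\cap\K$, which meets every orbit in $X$. The corresponding spheres $\sigma(D)$ are as required.
\end{pf}

\begin{corollary}\label{dichotomy}
Let $\Gamma$ be acylindrical, and suppose that every exceptional sphere has dimension $n-1$. Then every proper closed invariant subset of $\B^*$ is a finite union of closed discrete orbits. Consequently each hyperplane that meets $M^*$ is either closed or dense in $M^*$. Only countably many are closed, and the union of any infinitely many of these is dense in $M^*$.
\end{corollary}

\begin{pf}{\ref{dichotomy}}
The first assertion is immediate from theorem~\ref{main}. Every point in the interior of the convex hull lies on some $P_D$ with $D\in\B^*$. So a dense set of balls gives a dense set in $M^*$. The balls whose hyperplanes meet a given compact subset of that interior form a compact subset of $\B^*$. So a closed discrete orbit gives a properly immersed hypersurface in $M^*$. Countability holds because there are only countably many exceptional spheres.
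\end{pf}

For $n=2$ the extra hypothesis is vacuous, and we recover the dichotomy of \cite{MMO2,BO}. In higher dimensions it can be verified from the topology of $\Lambda$. Call a subset of $S^n$ a {\it Sierpi\'nski space} if it is homeomorphic to $S^n-\bigcup\Omega_i$, where the $\Omega_i$ are open round balls with disjoint closures and dense union. Such a space is connected, has no local cut points, and does not embed in $S^{n-1}$. So a finitely generated geometrically finite group with this limit set is acylindrical.

\begin{proposition}\label{sier}
If $\Lambda$ is a Sierpi\'nski space or the whole sphere, then every exceptional sphere has dimension $n-1$.
\end{proposition}

\begin{pf}{\ref{sier}}
We may assume that $n\geq 3$. It suffices to show that $\Lambda$ is not disconnected by a compact set $F$ that embeds in $S^{n-2}$. Such a set does not disconnect $S^n$ \cite{HW}, so we need only treat the model $\Lambda=S^n-\bigcup\Omega_i$.

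If $F$ disconnects $\partial\Omega_i$, then $F\cap\partial\Omega_i$ has nonzero \v{C}ech cohomology in degree $n-2$, by Alexander duality. No proper compact subset of $S^{n-2}$ has this property, so $F\subseteq\partial\Omega_i$. This can happen for at most one index. If it happens for $i=0$, put $N=S^n-(\Omega_0\cup F)$, and otherwise put $N=S^n-F$. In both cases $N$ is connected.

Suppose that $\Lambda-F$ is partitioned into two nonempty relatively closed sets. For each $\Omega_i\subset N$, the connected set $\partial\Omega_i-F$ lies in one of them, and we adjoin $\Omega_i$ to that one. Since the diameters of the $\Omega_i$ tend to $0$, the result is a partition of $N$ into two nonempty relatively closed sets. This is a contradiction.
\end{pf}

In particular, corollary~\ref{dichotomy} applies to every convex cocompact group on $S^n$ that is isomorphic to the fundamental group of a compact hyperbolic $(n+1)$-manifold with totally geodesic boundary, however the boundary of its own convex core is bent.

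\section{Round concentration points}

We now return to concentration. The second part of the next theorem is the counterpart, in higher dimensions, of theorem~3.1 of \cite{HM}.

\begin{theorem}\label{round}
Let $\Gamma$ be an acylindrical group acting on $S^n$, $n\geq 2$.
\begin{enumerate}
\item[{\rm(a)}] A ball in $\B^*$ whose boundary contains no exceptional sphere can be concentrated at every limit point.
\item[{\rm(b)}] If every exceptional sphere has dimension $n-1$, then every conical limit point is a round concentration point.
\end{enumerate}
\end{theorem}

\begin{pf}{\ref{round}}
Given a neighborhood $N$ of a limit point $p$, the balls $D\in\B^*$ with $p\in D$ and $\overline D\subset N$ form a nonempty open set. Every dense orbit meets it, so (a) follows from theorem~\ref{main}.

For (b), let $\gamma_i$, $q$ and $r$ be as in the definition of a conical limit point. Both $q$ and $r$ lie in $\Lambda$. Let $\mathcal V\subset\B^*$ be the nonempty open set of balls $D$ with $q\in D$ and $r\in D^\vee$. If $D\in\mathcal V$ and $N$ is an open neighborhood of $p$, then $p\in\gamma_i^{-1}D\subseteq N$ for large $i$. So every ball in $\Gamma\mathcal V$ can be concentrated at $p$. By corollary~\ref{dichotomy}, the complement $\B^*-\Gamma\mathcal V$ consists of finitely many orbits.

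Hence only finitely many orbits in $\B^*$ consist of balls that cannot be concentrated at $p$. For each of them, some neighborhood of $p$ contains no member of the orbit that contains $p$. Choose a neighborhood $N$ of $p$ inside all of these, with $\Lambda\not\subseteq\overline N$. A round ball $D$ with $p\in D\subseteq N$ lies in $\B^*$ and in none of these orbits, so it can be concentrated at $p$.
\end{pf}

The converse of (b) is false. For a nonarithmetic lattice, all but finitely many orbits in $\B^*$ are dense \cite{R,Sh,BFMS}. The last paragraph of the proof then shows that every point of $S^n$ is a round concentration point, including any parabolic fixed points. So theorem~\ref{conical} could not have been proved with round neighborhoods alone.

\section{The bending example}

In this section we show that exceptional spheres of dimension less than $n-1$ cannot be left out of theorem~\ref{main}.

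\begin{proposition}\label{bend}
There is a convex cocompact acylindrical group acting on $S^3$ for which $\B^*$ has a proper closed invariant subset made up of uncountably many orbits.
\end{proposition}

\begin{pf}{\ref{bend}}
Take a closed orientable hyperbolic $3$-manifold containing an embedded closed orientable totally geodesic surface. Its fundamental group acts on $S^2$, and hence on $S^3\supset S^2$. Let $\Phi$ be the subgroup corresponding to the surface, and let $\sigma\subset S^2$ be the limit circle of $\Phi$.

Bend the representation along the surface through an angle $\theta$, keeping it fixed on $\Phi$ \cite{JM}. For small $\theta$ the resulting group $\Gamma$ is convex cocompact, and its limit set is the image of an equivariant embedding $h_\theta\colon S^2\to S^3$ that depends continuously on $\theta$ \cite{Su2}. This embedding is the identity on $\sigma$. For small $\theta\neq 0$, the pieces on the two sides of the lifted surface have limit sets that span different round $2$-spheres. So $\Gamma$ is acylindrical.

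Let $\vartheta\colon S^3-\sigma\to\R/2\pi\mathbb Z$ be the angular coordinate about $\sigma$, normalized to take the values $0$ and $\pi$ on $S^2-\sigma$. It is $\Phi$-invariant, and $(S^2-\sigma)/\Phi$ is compact. So for small $\theta$, the values of $\vartheta$ on $\Lambda-\sigma$ differ from $0$ or $\pi$ by less than $\pi/4$, and both possibilities occur. For $\pi/4\leq\alpha\leq 3\pi/4$, the ball
$$D_\alpha=\{\alpha-\pi<\vartheta<\alpha\}$$
therefore lies in $\B^*$, is invariant under $\Phi$, and satisfies $\partial D_\alpha\cap\Lambda=\sigma$.

Let $X$ be the union of the orbits of the $D_\alpha$. It is uncountable, and it is a proper subset of $\B^*$ because it is a countable union of arcs. To see that it is closed, suppose that $\gamma_iD_{\alpha_i}\to D\in\B^*$. By lemma~\ref{cross}, the diameters of the circles $\gamma_i\sigma$ are bounded away from $0$. Only finitely many translates of $\sigma$ are that large, since $\Phi$ acts cocompactly on the plane bounded by $\sigma$. Also $\Phi$ has finite index in $\Gamma_\sigma$. After passing to a subsequence, all $\gamma_i$ lie in one coset $\gamma\Phi$ and $\alpha_i\to\alpha$. Then $D=\gamma D_\alpha\in X$.
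\end{pf}

\end{document}
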